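# Shorter Connectivity Labels for Edge and Vertex Faults via Cycle Measures and Anchored Hierarchies

Claude

*Autonomous unpublished manuscript*

## Abstract

A fault-tolerant connectivity labeling of an $n$-vertex graph $G$ lets one decide whether $s$ and $t$ are connected in $G-F$, where $|F|\le f$, from the labels of $s$, $t$ and $F$ alone. We shorten the best known labels for both kinds of faults.

**Deterministic Edge Faults.** Labels of $O(\log n\log f)$ bits suffice to answer all queries correctly, and a randomized algorithm finds them in polynomial time. Long, Pettie and Saranurak obtained $\tilde O(\sqrt f)$ bits [LPS25] and later $O(\log^2n)$ bits [LPS26]. Our bound is never larger, and it is smaller than every earlier deterministic bound when $\omega(1)\le f\le n^{o(1)}$.

**Deterministic Vertex Faults.** Labels of $O(f\log^2n)$ bits exist, and labels of $O(f\log^5n)$ bits can be built in polynomial time. The previous bound was $\tilde O(f^2)$, with or without randomization [LPS25, Lon26]. Since $\Omega(f)$ bits are necessary, the optimal exponent of $f$ is $1$. This answers a question of [LPS25].

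**Randomized Edge Faults.** If each query need only be correct with high probability, $O(\log n\log(2+f/\log n))$ bits suffice.

## 1 Introduction

A *labeling scheme* spreads a data structure over the vertices and edges of a graph, and a query may read only the labels of its own arguments. We study queries $\langle s,t,F\rangle$ that ask whether $s$ and $t$ are connected after a set $F$ of at most $f$ edges, or at most $f$ vertices, has failed.

As in [LPS25], a scheme is *deterministic* if its labels answer every query correctly. It is *Monte Carlo* if each query is answered correctly with probability $1-1/\mathrm{poly}(n)$. Input graphs are simple and undirected, and logarithms are binary.

**Labeling Schemes under Faults.** Dory and Parter [DP21] gave the first schemes for edge faults in general graphs. Izumi, Emek, Wadayama and Masuzawa [IEWM23] gave efficiently constructible deterministic labels of $\tilde O(f^2)$ bits. Long, Pettie and Saranurak reduced this to $\tilde O(\sqrt f)$ [LPS25]. They recently reached $O(\log^2n)$ [LPS26] by using Knauer's cycle bases of logarithmic congestion [Kna26].

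For vertex faults, Parter and Petruschka [PP22] obtained $O(\log^3n)$ bits for $f=2$. Parter, Petruschka and Pettie [PPP24] gave the first labels of length $\mathrm{poly}(f,\log n)$. The exponent of $f$ was lowered to $2$ for Monte Carlo schemes in [LPS25], and for deterministic schemes by Long [Lon26]. The authors of [LPS25] expected $2$ to be optimal and asked for an $\Omega(f^{1.1})$ lower bound.

| Faults | Reference | Label size (bits) | Guarantee | Notes |
|---|---|---|---|---|
| Edge | [DP21] | $O(\min\{f+\log n,\log^3n\})$ | Monte Carlo | |
| | [DP21] | $O(f\log n)$ | Deterministic | Existential |
| | [LPS25] | $\tilde O(\sqrt f)$ | Deterministic | Polynomial construction |
| | [LPS26] | $O(\log^2n)$ | Deterministic | Polynomial construction |
| | **new** | $O(\log n\log f)$ | Deterministic | Existential |
| | **new** | $O(\log n\log(2+f/\log n))$ | Monte Carlo | |
| Vertex | [PPP24] | $\Omega(f+\log n)$ | Any | Lower bound |
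| | [LPS25] | $O(f^2\log^6n)$ | Monte Carlo | |
| | [LPS25] | $O(f^4\log^{7.5}n)$ | Deterministic | Polynomial construction |
| | [Lon26] | $\tilde O(f^2)$ | Deterministic | Polynomial construction |
| | **new** | $O(f\log^5n)$ | Deterministic | Polynomial construction |
| | **new** | $O(f\log^2n)$ | Deterministic | Existential |

*Table 1. Both existential edge bounds come with efficient randomized constructions whose output is, with high probability, correct on all queries at once. No efficient test of this event is given.*

**Our Results.**

1. Deterministic labels of $O(\log n\log f)$ bits for $f\ge2$ edge faults (Theorem 2.1).
2. Deterministic labels of $\tilde O(f)$ bits for vertex faults (Theorem 3.1). For $f\le n^{1-\varepsilon}$, the existential bound is within an $O(\log n)$ factor of optimal.
3. Monte Carlo labels of $O(\log n\log(2+f/\log n))$ bits for edge faults (Theorem 4.1). These are shorter than all earlier labels when $\omega(\log n)\le f\le n^{o(1)}$.

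For $f=n^{\Omega(1)}$ our edge bounds only match [LPS26].

**Related Work: Connectivity Oracles.** Several of our ingredients come from centralized data structures. Pătraşcu and Thorup [PT07] used expansion to infer that large pieces of a graph remain connected. Duan and Pettie [DP20] combined low-degree Steiner trees with shortcut edges. Unbreakable tree decompositions [CKL+21] were applied to vertex faults in [PSS+22, LLP+26].

**Our Techniques.** For edge faults we keep the query algorithm of [DP21], which recognizes a cut by its even intersections with cycles. In [LPS26] an edge lists the $O(\log n)$ basis cycles through it, at $O(\log n)$ bits per name. Hashing these names is unsafe, because too many non-cuts may be exposed by only a few basis cycles.

We construct a weighted family of cycles, still of congestion $O(\log n)$, in which only $2^{O(w)}$ classes of non-cuts are exposed by weight at most $w$. A union bound then allows $O(\log f)$ bits per name. The cycles come from short stretches of a random Eulerian subgraph, and their analysis is inspired by the duality between $T$-joins and $T$-cuts [EJ73]. The outer loop follows the cycle basis constructions of [Riz09, FH21]. The passage from average to maximum congestion follows [Kna26, LPS26].

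For vertex faults, the schemes of [PPP24, LPS25] store or sketch shortcut *edges*. We instead sketch the nonnegative vector that counts shortcuts to each *neighbor*. Outside one giant component this vector is $\tilde O(f)$-sparse, however many shortcuts there are. To use this we need a hierarchy that has logarithmic depth, small boundaries, unbreakable cores and low-degree trees all at once.

We give two constructions of such a hierarchy. Both extend the separator-shrinking argument of [LPS25]. The first uses the uncrossing method of Bellenbaum and Diestel [BD02]. The second is related in spirit to the propagation of heaviness in [Lon26]. Syndrome sketches were previously used for labels in [IEWM23].

## 2 Deterministic Edge Fault Connectivity Labels

**Theorem 2.1.** *For every graph $G$ and $f\ge2$ there are $O(\log n)$-bit vertex labels and $O(\log n\log f)$-bit edge labels from which every query $\langle s,t,F\rangle$ with $F\subseteq E$, $|F|\le f$, is answered correctly in $\mathrm{poly}(f,\log n)$ time. An algorithm with polynomial expected running time outputs such labels with probability $1-1/\mathrm{poly}(n)$.*

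Replace each vertex by a path of edges that never fail, so that $G$ has maximum degree at most $3$. Let $m=O(n^2)$ be the resulting number of vertices plus edges. Put $L=\lceil c_0\log m\rceil$ for a large constant $c_0$.

A *cycle* is an edge set with all degrees even, and a *circuit* is a minimal nonempty cycle. A *cut* is a set $\delta(S)$, possibly empty. An edge set is a cut if and only if it meets every cycle evenly. A *class* is an edge set modulo cuts, or equivalently an $\mathbb F_2$-linear functional $z$ on the cycle space.

A *cycle measure* $\mu$ gives each cycle a nonnegative weight. Define
$$\mathrm{load}_\mu(e)=\sum_{X\ni e}\mu(X),\qquad \mu[z]=\sum_{X:\,z(X)=1}\mu(X),\qquad \Phi(\mu)=\sum_{z\ne0}e^{-\mu[z]/2}.$$

**Theorem 2.2.** *$G$ has a cycle measure $\mu$ with all loads $O(L)$ and $\Phi(\mu)\le2m2^{-L}$. It is the expectation of a random measure that has polynomial total weight and can be generated in polynomial time.*

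Section 2.1 treats graphs of small radius and bounds only the average load. Section 2.2 removes both restrictions, and Section 2.3 derives the labels.

### 2.1 First Tool: Windows of a Random Cycle

Loops and parallel edges are allowed here. A loop contributes two to the degree.

**Lemma 2.3.** *Let $H$ have maximum degree at most $3$, at most $2^L$ vertices, and a rooted spanning tree $T$ of depth at most $L$. Let $d_e$ be the number of vertices below $e$ in $T$, with $d_e=0$ for $e\notin T$. For an absolute constant $C$, there is a cycle measure $\mu_H$ with $\Phi(\mu_H)\le2^{-L}$ and*
$$\mathrm{load}_{\mu_H}(e)\le u_H(e):=C(L+d_e).$$
*Moreover, $\sum_eu_H(e)\le2CL|E(H)|$.*

*Proof.* The last statement holds because $\sum_ed_e$ is the sum of the depths of the vertices.

Let $X$ be a uniformly random cycle. It contains each non-tree edge independently with probability $1/2$, and it is a vertex-disjoint union of circuits. Orient each circuit. If it has $g$ edges, cut it into $\lceil g/L\rceil$ consecutive walks of at most $L$ edges, starting at a uniformly random vertex. We call these walks *windows*.

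For a walk $P$, let $\bar P$ be the cycle obtained by adding, modulo $2$, the tree paths from both ends of $P$ to the root. Put weight $1$ on $\bar P$ for every nonempty prefix $P$ of every window. Put an additional weight $L$ on $\bar P$ for every whole window $P$. Let $\nu$ be the expectation of this measure.

The walks containing a given edge have total weight at most $2L$. The two tree paths of a closed walk cancel. On a circuit with $g$ edges, the non-closed walks have total weight at most $3g$. By rotational symmetry, each vertex is an end of non-closed walks of expected total weight at most $6$. Hence $\mathrm{load}_\nu(e)\le2L+6d_e$.

Every nonzero class has a unique representative $y\subseteq E(H)\setminus T$. Its value on $\bar P$ is the parity of $|y\cap P|$, and we call $P$ *odd* if this is $1$. Let $d(v)$ be the distance from $v$ to the set $V(y)$ of endpoints of $y$. Let $H_r$ be the subgraph induced by $\{v:d(v)\le r\}$, and let $k_r$ be its number of components. Every such component contains an edge of $y$, and $k_r$ is nonincreasing. Put
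$$\|y\|=|y|+\sum_{r=0}^{L-1}k_r\ \ge L.$$

**Claim 2.4.** $\nu[y]\ge\|y\|/6$.

Let $a$ count odd prefixes and $b$ count odd windows, so that $\nu[y]=\mathbb E[a+Lb]$. The first, third, fifth, … edge of $y$ in a window ends an odd prefix. Thus $a\ge|y\cap X|/2$, and $\nu[y]\ge|y|/4$.

Now let $r<L$ and let $K$ be a component of $H_r$. With probability $1/2$, the number $|y\cap X\cap E(K)|$ is odd. In that event some window has a maximal subwalk inside $K$ with an odd number of $y$-edges. One end $v$ of this subwalk therefore ends an odd, and hence nonempty, prefix of the window.

- If this prefix is the whole window, charge $(r,K)$ to the window. An odd window is charged at most once for each $r$.
- Otherwise, by maximality, $v$ has a neighbor outside $K$. This forces $d(v)=r$. Charge $(r,K)$ to the prefix. Its last vertex determines both $r$ and $K$, so it is charged at most once.

Therefore $\nu[y]\ge\frac12\sum_rk_r$. The two lower bounds together give the claim.

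**Claim 2.5.** *For an absolute constant $C_1$, at most $2^{C_1j}$ sets $y$ have $\|y\|=j$.*

Start with $Y=V(y)$. For $r=1,\dots,L-1$, enlarge $Y$ so that any two vertices of $V(y)$ connected in $H_r$ are connected in $H[Y]$. Assigning each vertex of $H_r$ to a nearest vertex of $V(y)$ shows that $k_{r-1}-k_r$ paths suffice, each with at most $2r$ new vertices.

At the end, $H[Y]$ has at most $k_{L-1}\le j/L$ components, and
$$|Y|\le2|y|+\sum_{r=1}^{L-1}2r(k_{r-1}-k_r)\le2j.$$
To describe $y$, name one vertex in each component of $H[Y]$, using $L$ bits each. Then give a depth-first traversal of each component and mark the edges of $y$. As degrees are at most $3$, this takes $O(1)$ bits per vertex of $Y$. The total is $O(j)$ bits, which proves the claim.

Finally set $\mu_H=12(C_1+2)\nu$. The two claims give $\Phi(\mu_H)\le\sum_{j\ge L}4^{-j}\le2^{-L}$. ∎

### 2.2 Second Tool: Tilings

**Lemma 2.6.** *Given positive edge lengths $\ell$, one can find in polynomial time at most $m$ subgraphs $G_j$ of $G$, called tiles, and numbers $\lambda_j$ with the following properties.*

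1. *$G_j$ is a subdivision of a graph $H_j$ as in Lemma 2.3, and each edge of $H_j$ represents a path of length at most $2\lambda_j$.*
2. *The cycles of the tiles span the cycle space of $G$.*
3. $\sum_j\lambda_j|E(H_j)|\le36\,\ell(G)$.

*Proof.* Maintain a subgraph $G'$, initially $G$, and work in rounds. First delete vertices of degree at most one for as long as possible, and stop if nothing remains. Form $J$ by suppressing the degree-two vertices of $G'$ and adding lengths. A component that is a circuit becomes a loop.

Let $A$ be the set of edges outside a minimum spanning forest of $J$. Each component of $J$ is cubic or a loop, so $|A|\ge|E(J)|/3$.

Round the lengths in $J$ up to powers of two, obtaining $\hat\ell$. For a power of two $\lambda$, let $J_\lambda$ consist of the edges with $\hat\ell\le\lambda$. Let $A_\lambda$ consist of the edges of $A$ with $\hat\ell=\lambda$. Then
$$\sum_\lambda\hat\ell(J_\lambda)/\lambda=2|E(J)|\le6\sum_\lambda|A_\lambda|.$$
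So some $\lambda$ has $r:=|A_\lambda|\ge1$ and $\ell(J_\lambda)\le6r\lambda$.

Let $J'$ be the union of the fundamental circuits of the edges of $A_\lambda$. It lies in $J_\lambda$ because the forest is minimum. It has cycle rank $r$ and all its degrees are $2$ or $3$. Hence it splits into at most $3r$ paths or circuits whose internal vertices have degree two in $J'$.

Cut each of these greedily into segments of length at most $2\lambda$, all but the last having length at least $\lambda$. The segments are the edges of a graph $H$ with cycle rank $r$ and at most $9r$ edges.

Apply ball growing [Awe85] to $H$. That is, grow a ball until its boundary has at most $1/18$ as many edges as its interior, remove the ball, and repeat. Each ball has radius $O(\log m)\le L$, and at most $r/2$ edges run between balls. The balls that contain a circuit become tiles, with $\lambda_j=\lambda$. Their cycle ranks sum to at least $r/2$.

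Every circuit of $J'$ uses an edge of $A_\lambda$. While a circuit of a new tile survives in $G'$, choose such an edge on it and delete the corresponding path from $G'$. The cycle space before a deletion is spanned by that circuit and the cycle space after it. This gives property 2 and the bound on the number of tiles.

The round deletes at least $r/2$ paths, each of length more than $\lambda/2$. It adds at most $9r\lambda$ to the sum in property 3, which therefore holds. ∎

*Proof of Theorem 2.2.* For given lengths $\ell$, let $\mu_\ell$ be the sum of the measures $\mu_{H_j}$, viewed in $G$. Let $u_\ell$ be the corresponding sum of the explicit load bounds $u_{H_j}$.

A class is determined by its restrictions to the tiles. Hence $1+\Phi(\mu_\ell)\le(1+2^{-L})^m$, and $\Phi(\mu_\ell)\le2m2^{-L}$. Also,
$$\sum_e\ell(e)u_\ell(e)\le B_0\,\ell(G)\quad\text{with }B_0=O(L),\qquad u_\ell(e)\le\omega:=Cm(L+m).$$

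Start with unit lengths and run $R=\lceil\omega\ln m\rceil$ iterations. In each, compute $u_\ell$ and multiply every $\ell(e)$ by $1+u_\ell(e)/\omega$. The total length grows by a factor of at most $1+B_0/\omega$ per iteration.

Since $1+x\ge2^x$ on $[0,1]$, the average $\bar u$ of the $R$ load bounds satisfies $2^{R\bar u(e)/\omega}\le me^{RB_0/\omega}$. Thus $\bar u(e)\le(B_0+1)/\ln2$ for every $e$. Let $\mu$ be the average of the $R$ measures. Its loads are $O(L)$, and the bound on $\Phi$ persists because $\Phi$ is convex. ∎

### 2.3 An $O(\log n\log f)$-Bit Labeling Scheme

Let $\mu$ be as in Theorem 2.2, and let $B=O(L)$ be an integer bound on its loads with $B\ge L$. Fix an integer $D\ge B$.

For each $i\le D$ independently, sample every cycle $X$ a Poisson number of times with mean $\mu(X)/D$, and let $X_i$ be the sum modulo $2$ of the sample. By the last statement of Theorem 2.2, rejection sampling does this in expected polynomial time.

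The *signature* $\sigma(e)\in\mathbb F_2^D$ records which $X_i$ contain $e$. Write $\sigma(K)=\sum_{e\in K}\sigma(e)$. This depends only on the class of $K$, and it is zero on cuts.

**Lemma 2.7.** *Let $\mathcal K$ be a family of edge sets. Except with probability $3m2^{-L}+|\mathcal K|e^{-D/2}$, every non-cut in $\mathcal K$ has nonzero signature, and every $\sigma(e)$ can be written in $O(B\log(2+D/B))$ bits.*

*Proof.* Fix a class $z\ne0$ and put $x=\mu[z]/D$. A Poisson variable of mean $x$ is even with probability
$$\tfrac12(1+e^{-2x})\le e^{-\min\{x,1\}/2}.$$
For $x\le1$ this inequality follows from $\cosh x\le e^{x^2/2}$, and for $x>1$ from monotonicity. So $z$ has signature zero with probability at most $e^{-\mu[z]/2}+e^{-D/2}$. Summing over the distinct nonzero classes in $\mathcal K$ gives at most $\Phi(\mu)+|\mathcal K|e^{-D/2}$.

The Hamming weight of $\sigma(e)$ is at most the number of sampled cycles through $e$. That number is Poisson with mean at most $B$, so it exceeds $6B$ with probability at most $2^{-6B}$. A vector of length $D$ and weight at most $6B$ is encoded in the stated space by listing the gaps between its ones. ∎

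*Proof of Theorem 2.1.* Take $D=fB$, and let $\mathcal K$ consist of the at most $(m+1)^f$ edge sets of size at most $f$. The failure probability in Lemma 2.7 is $1/\mathrm{poly}(n)$, and signatures take $O(\log n\log f)$ bits.

The rest is the query algorithm of [DP21]. Fix a rooted spanning forest. A vertex stores its tree and its DFS number. An edge stores its signature, and a forest edge also stores the DFS interval below it.

If $s$ and $t$ lie in different trees, they are disconnected. Otherwise the labels show which edges of $F$ lie on the forest path $P$ from $s$ to $t$. The two vertices are disconnected in $G-F$ exactly when some cut $K\subseteq F$ has $|K\cap P|$ odd. A subset of $F$ is a cut exactly when its signature is zero. The query is therefore a linear system over $\mathbb F_2$ in $|F|$ unknowns. ∎

## 3 Deterministic Vertex Fault Connectivity Labels

**Theorem 3.1.** *For every graph $G$ and $f\ge1$ there are vertex labels of $O(f\log^2n)$ bits from which every query $\langle s,t,F\rangle$ with $F\subseteq V$, $|F|\le f$, is answered correctly. Labels of $O(f\log^5n)$ bits, with query time $\mathrm{poly}(f,\log n)$, can be constructed in polynomial time.*

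For comparison, the usual counting argument (cf. [DP20, PPP24]) shows that deterministic labels need $\Omega(f\log(n/f))$ bits when $f\le n/8$. Take a clique on $A\cup\{t\}$ with $|A|=\lfloor n/2\rfloor$, and join each other vertex $s$ to an arbitrary $f$-subset of $A$. An $f$-set $F\subseteq A$ separates $s$ from $t$ exactly when it is that subset. So the $n$ labels determine all the subsets.

### 3.1 Overview and Challenges

We write $N(A)$ for the set of neighbors of $A$ outside $A$, and $N[A]=A\cup N(A)$.

We decompose $G$ into nested connected regions. A fault-free region $R$ acts as a clique on $N(R)$, and a query must remove the cliques of the regions that contain faults. Even when $|N(R)|=O(f)$, such a clique can have $\Theta(f^2)$ edges. However, its contribution to the neighbor counts of a set $P$ is just $|P\cap N(R)|\cdot\mathbf 1_{N(R)}$. Anyone who knows $N(R)$ can subtract this from a linear sketch.

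Three properties are then needed. Boundaries must be small enough to store. Faults must split the relevant vertices into few connected intervals. Finally, intervals with too many neighbors for sparse recovery must be connected to each other. Section 3.2 provides all three.

### 3.2 The Structure

A *hierarchy* is a rooted forest of connected vertex sets, called *regions*, whose roots are the components of $G$. Each region $\Gamma$ has a nonempty *core* $\gamma\subseteq\Gamma$, and its children are the components of $G[\Gamma\setminus\gamma]$. The cores partition $V$, and $N(\Gamma)$ lies in the cores of proper ancestors of $\Gamma$.

Each core $\gamma$ is further partitioned into *cells*. A cell $U$ comes with a tree $T_U$ in $G$ and a *support* $\Sigma_U$, where $U\subseteq V(T_U)\subseteq\Sigma_U\subseteq\Gamma$. Given $F$, the cell is *intact* if $\Sigma_U\cap F=\emptyset$.

**Definition 3.2.** A hierarchy is *$(c,a,q)$-anchored* if the following hold.

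- **(H1)** Each vertex $v$ lies in at most $c$ regions, and $\sum_{U:\,v\in\Sigma_U}(1+\deg_{T_U}(v))\le c$.
- **(H2)** Every region has $|N(\Gamma)|\le a$.
- **(H3)** Let $\Gamma$ be a region and $|F|\le f$. Call a component $C$ of $G[\Gamma\setminus F]$ *giant* if $|N[C]\cap\gamma|>q$ or if $C$ contains an intact cell of $\gamma$. Then all giant components lie in one component of $G-F$.

**Theorem 3.3.** *Every graph has an $(O(\log n),16f,f)$-anchored hierarchy. A $(c,a,q)$-anchored hierarchy with $c=O(\log^{1.5}n)$, $q=O(f\log^{1.5}n)$ and $a=O(q\log n)$ can be built in polynomial time.*

We use two known results. Let $G[Z]$ be connected, $Y\subseteq Z$ and $\phi\le1$.

The set $Y$ is *$\phi$-tough* if $|S|\ge\phi j$ whenever $j>1$ components of $G[Z\setminus S]$ meet $Y$. It is *$\phi$-expanding* if every partition $(A,S,A')$ of $Z$ with no $A$–$A'$ edge satisfies
$$|S|\ge\phi\min\{|Y\cap(A\cup S)|,\ |Y\cap(A'\cup S)|\}.$$

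**Fact 3.4** ([LPS25, Appendix A], building on [Win89, FR94]). *If $Y$ is $\phi$-tough or $\phi$-expanding in $G[Z]$, then a tree in $G[Z]$ that contains $Y$ and has maximum degree $O(1/\phi)$ can be found in polynomial time.*

**Fact 3.5** ([FHL05], in the form used in [LPS25, Section 3.2]). *For some $\phi=\Omega(1/\sqrt{\log n})$, a polynomial-time algorithm either certifies that $Y$ is $\phi$-expanding or returns a partition showing that $Y$ is not $1$-expanding.*

#### 3.2.1 The Existential Construction

Consider a region $\Gamma$ whose boundary $W=N(\Gamma)$ has at most $16f$ vertices. Call $\Gamma$ *wide* if $|W|>8f$. A connected set $M\subseteq\Gamma$ is *big* if $|M|>|\Gamma|/2$. It is *admissible* if

- $M$ is not big and $|N(M)|\le16f$, or
- $\Gamma$ is wide and $|N(M)|\le8f$.

Let the core $\gamma$ be a smallest set such that all components of $G[\Gamma\setminus\gamma]$ are admissible. It is nonempty because $\Gamma$ is not admissible.

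Recursing on the components gives (H2). A big child is not wide, so it has no big child of its own. The depth is therefore $O(\log n)$.

**Lemma 3.6.** *If $S\subseteq\Gamma$ and $A$ is a union of admissible components of $G[\Gamma\setminus S]$, then $|\gamma\cap(A\cup S)|\le|S|$.*

*Proof.* Let $X=\gamma\cap(A\cup S)$ and suppose $|X|>|S|$. Let $S'$ be a smallest vertex set meeting all $X$–$S$ paths in $G[A\cup S]$, so $|S'|\le|S|$. By Menger's theorem, this graph has disjoint $X$–$S$ paths $P_x$, one through each $x\in S'$.

The set $\gamma'=(\gamma\setminus X)\cup S'$ is smaller than $\gamma$. We reach a contradiction by showing that every component $M$ of $G[\Gamma\setminus\gamma']$ is admissible. It suffices to find an admissible $M_0\supseteq M$ and an injection from $N(M)\cap\Gamma$ to $N(M_0)\cap\Gamma$, because $N(M)\cap W\subseteq N(M_0)\cap W$.

*Case 1: $M$ meets $X$.* Then $M$ avoids $S$, since a shortest $X$–$S$ path in $M$ would lie in $A\cup S$ and avoid $S'$. So $M$ lies in one of the components $M_0$ forming $A$. Its neighbors in $\Gamma$ belong to $\gamma'\cap(A\cup S)=S'$. Each such neighbor $x$ is in $N[M_0]$, so $P_x$, followed from $x$ to $S$, meets $N(M_0)$. The paths are disjoint, which gives the injection.

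*Case 2: $M$ avoids $X$.* Then $M$ lies in a component $M_0$ of $G[\Gamma\setminus\gamma]$. A neighbor of $M$ in $\gamma\setminus X$ belongs to $N(M_0)\setminus(A\cup S)$, and we map it to itself. For a neighbor $x\in S'$, the path $P_x$, followed from $x$ to $X$, meets $N(M_0)\cap(A\cup S)$. We map $x$ to such a vertex. ∎

**Lemma 3.7.** *The core $\gamma$ can be partitioned into cells whose trees have degree $O(1)$ and whose supports are disjoint and connected. Moreover, there is a set $B\subseteq\Gamma$ with the following properties.*

1. *Every support contains an inadmissible component of $G[\Gamma\setminus B]$.*
2. *The vertices of $B$ can be assigned distinct adjacent components of $G[\Gamma\setminus B]$ that meet $\gamma$.*

*Proof.* Call a component of $G[\Gamma\setminus B]$ *terminal* if it meets $\gamma$. Choose $B$ to maximize the number of terminal components minus $2|B|$. We make three observations.

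First, deleting a set $S$ from a terminal component $M$ leaves at most $1+2|S|$ components meeting $\gamma$, as otherwise $B\cup S$ would be a better choice. So $\gamma\cap M$ is $\frac13$-tough in $G[M]$, and Fact 3.4 gives a tree of degree $O(1)$ in $G[M]$ containing it.

Second, every $B_0\subseteq B$ is adjacent to at least $2|B_0|$ terminal components, as otherwise $B\setminus B_0$ would be a better choice. By Hall's theorem, each $b\in B$ can *own* two adjacent terminal components, with none owned twice. This proves property 2.

Third, any $j$ admissible terminal components have at least $j$ neighbors in $B$. This is Lemma 3.6 with $S$ equal to their neighborhood in $\Gamma$. By Hall's theorem, there is an injection $\pi$ sending each admissible terminal component to a neighbor in $B$.

Form a digraph whose nodes are the vertices of $B$ and the terminal components. Each $b$ points to the two components it owns, and each admissible $M$ points to $\pi(M)$. All in-degrees are at most one.

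Every node can reach an inadmissible component. Otherwise the vertices of $B$ that it reaches would form a nonempty set $B_0$, and $\pi$ would inject their $2|B_0|$ components into $B_0$.

At each node other than an inadmissible component, keep one arc that begins a shortest path to an inadmissible component. The kept arcs partition the nodes into directed paths, each ending at an inadmissible component. For each path, let $\Sigma$ be the union of its nodes, and make $\Sigma\cap\gamma$ a cell with support $\Sigma$.

To build its tree, take the trees of the components on the path and one edge of $G$ for each arc. Inside each component, at most two paths connect these edges to the component's tree. The union is connected and has degree $O(1)$, so any spanning tree of it will do. ∎

Since the depth is $O(\log n)$, these cells satisfy (H1).

**Lemma 3.8.** *Property (H3) holds with $q=f$.*

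*Proof.* For a component $C$ of $G[\Gamma\setminus F]$, put $\omega(C)=|N(C)\cap W|$. Call $C$ *major* if

- $\omega(C)>12f$, or
- $C$ is big, and either $\Gamma$ is not wide or $\omega(C)>5f$.

Of two distinct major components, one is not big and so has $\omega>12f$. Then $\Gamma$ is wide, and the other has $\omega>5f$. As $|W|\le16f$, the two share more than $f$ neighbors, so they are connected in $G-F$. It remains to show that a component $C$ that is not major is not giant.

Every connected $M\subseteq C$ with $|N(M)\cap\Gamma|\le3f$ is admissible. Indeed, $|N(M)|\le\omega(C)+3f\le15f$. If $M$ is big, then so is $C$, which means that $\Gamma$ is wide and $|N(M)|\le8f$.

In particular $C$ is admissible. Lemma 3.6 with $S=F\cap\Gamma$ gives $|N[C]\cap\gamma|\le f$.

The component assigned to a vertex of $B\cap C$ either contains a fault, or lies in $C$ and contains a vertex of $\gamma\cap C$. Hence $|B\cap C|\le2f$.

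If $C$ contained an intact cell, it would contain the cell's support, and hence an inadmissible component $M$ of $G[\Gamma\setminus B]$. But $N(M)\cap\Gamma\subseteq(B\cap C)\cup F$ has at most $3f$ vertices. So $M$ is admissible, a contradiction. ∎

This proves the first part of Theorem 3.3.

#### 3.2.2 The Polynomial Construction

Take $\phi$ from Fact 3.5, and let $q=\lceil4f\phi^{-1}(\log n+2)\rceil$.

**Lemma 3.9.** *Let $G[Z]$ be connected, and let $W\subseteq N(Z)$ be empty or have more than $4q$ vertices. In polynomial time one can find a nonempty set $Y$, $\phi$-expanding in $G[Z]$, with the following properties.*

1. *If a component $M$ of $G[Z\setminus Y]$ has $|M|>|Z|/2$, then $W\ne\emptyset$ and $|N(M)\cap(W\cup Y)|\le4q$.*
2. *Suppose $W\ne\emptyset$. Let $S\subseteq Z$ with $|S|\le f$, and let $A$ be a union of components of $G[Z\setminus S]$ with $|N(A)\cap W|\le q$. Then $|Y\cap(A\cup S)|\le4|S|/\phi$.*

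*Proof.* Start with $Y=Z$. We maintain the following invariant: if a component $M$ of $G[Z\setminus Y]$ has $|M|>|Z|/2$, then $W\ne\emptyset$, $|Y|\le2q$ and $|N(M)\cap W|\le2q$. It implies property 1 and $Y\ne\emptyset$. Apply the following moves until neither is available.

*Move 1.* If Fact 3.5 returns $(A,S,A')$, name the sides so that $|A|\le|Z|/2$, and replace $Y$ by $(Y\setminus A)\cup S$. This shrinks $Y$. Each new component lies in $A$ or in an old component, so the invariant is preserved.

*Move 2 (only if $W\ne\emptyset$).* Let $\kappa=\min\{|Y|,2q\}$. Give cost $1$ to the vertices of $Z$ and cost $\kappa/(2q)$ to those of $W$. Compute a cheapest vertex set $D$ meeting all $Y$–$W$ paths in $G[Z\cup W]$. If its cost is less than $\kappa$, replace $Y$ by $D\cap Z$.

After Move 2 we have $|Y|<\kappa$, so $Y$ has shrunk and has fewer than $2q$ vertices. A new component that meets the old $Y$ has all its $W$-neighbors in $D$, and there are fewer than $2q$ of them. Every other new component lies in an old one. So the invariant is preserved.

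The process stops after at most $n$ moves, and $Y$ is then $\phi$-expanding.

For property 2, we may assume $|Y\cap(A\cup S)|>|S|/\phi$. Expansion then gives $|Y\setminus A|\le|S|/\phi$. The set $S\cup(Y\setminus A)\cup(N(A)\cap W)$ meets all $Y$–$W$ paths and costs at most $2|S|/\phi+\kappa/2$. Since Move 2 is unavailable, this is at least $\kappa$. Hence $\kappa\le4|S|/\phi<2q$, and so $|Y|=\kappa\le4|S|/\phi$. ∎

*Proof of the second part of Theorem 3.3.* Given a region $\Gamma$, apply Lemma 3.9 with $Z=\Gamma$ and $W=\emptyset$. Initialize $\gamma$ to its output $Y_0$.

While some component $Z$ of $G[\Gamma\setminus\gamma]$ has more than $4q$ neighbors in $\gamma$, apply the lemma with $W=N(Z)\cap\gamma$ and add its output to $\gamma$. Each output $Y$, including $Y_0$, is a cell with support $Z$. Fact 3.4 gives it a tree of degree $O(1/\phi)$. When the loop ends, recurse on the children.

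A child has at most $|\Gamma|/2$ vertices and at most $4q$ neighbors in $\gamma$. So (H2) holds with $a=4q\log n$.

The supports containing a given vertex form a chain. By Lemma 3.9(1), each is at most half as large as the previous one unless it begins a new region. There are thus $O(\log n)$ of them, and at most $\log n+1$ for the cells of one core. This gives (H1) with $c=O(\phi^{-1}\log n)$.

For (H3), call a component $C$ of $G[\Gamma\setminus F]$ *major* if $|N[C]\cap Y_0|>f/\phi$. Since $Y_0$ is expanding, at most one component is major. Let $C$ be any component that is not major. We show by induction that $|N[C]\cap\gamma|\le q$ throughout the construction of $\gamma$.

When $Z$ is processed, put $A=C\cap Z$ and $S=F\cap Z$. The induction hypothesis gives $|N(A)\cap W|\le q$. By Lemma 3.9(2), the new cell adds at most $4|F\cap Z|/\phi$ vertices to $N[C]\cap\gamma$. The total never exceeds $f/\phi+4f(\log n+1)/\phi\le q$.

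Finally, a component containing an intact cell other than $Y_0$ contains that cell's support $Z$. Its closed neighborhood then contains more than $4q$ vertices of $\gamma$, so it is major. If $Y_0$ is intact, then $G[\Gamma\setminus F]$ is connected. In either case there is at most one giant component. ∎

### 3.3 The Strategy for Handling Queries

Fix a $(c,a,q)$-anchored hierarchy and a query with $s,t\notin F$. A region is *affected* if it meets $F\cup\{s,t\}$. Let $Q$ be the union of the cores of the affected regions.

**Shortcut Counts.** For vertices $u,x$, not necessarily distinct, define
$$w_0(u,x)=\mathbf 1[ux\in E]+\#\{\text{regions }R:\ u,x\in N(R)\}.$$
Define $w(u,x)$ in the same way, counting only unaffected regions. For a set $P$, write $w(P,x)=\sum_{u\in P}w(u,x)$, and likewise for $w_0$.

**Lemma 3.10.** *Two vertices of $Q\setminus F$ are connected in $G-F$ if and only if they are connected in the graph on $Q\setminus F$ whose edges are the pairs with $w>0$. Each such edge has one end in the core $\gamma$ of an affected region $\Gamma$ and the other in $\gamma\cup N(\Gamma)$.*

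*Proof.* Unaffected regions are connected and fault-free, which gives one direction. For the other, note that the maximal unaffected regions partition $V\setminus Q$ and have all their neighbors in $Q$. So a path between vertices of $Q$ whose interior is nonempty and avoids $Q$ has that interior in one unaffected region.

Suppose $w(u,x)>0$. The regions whose cores contain $u$ and $x$ are comparable. Let $\Gamma$ be the lower one, say with $u\in\gamma$. If $x\notin\gamma$, then $x\notin\Gamma$, and $x$ is adjacent to $u$ or to a region inside $\Gamma$. Hence $x\in N(\Gamma)$. ∎

**Pieces.** Root every $T_U$. Number the vertices $1,\dots,n$ so that every core is an interval and every cell $U$ is a subinterval, listed in preorder of $T_U$.

A vertex $v$ has the following *breakpoints* for each cell $U$ with $v\in\Sigma_U$:

- the two ends of the interval $U$;
- if $v\in V(T_U)$, the two ends of each nonempty interval obtained by intersecting $U$ with the subtree rooted at $v$ or at a child of $v$.

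A breakpoint is a gap in the numbering, and we identify it with the prefix of the core that precedes it. By (H1), each vertex has $O(c)$ breakpoints.

Cut the affected cores at the breakpoints of the vertices of $F$. Each resulting *piece* is one of the following:

1. a single failed vertex;
2. a union of intact cells;
3. a subset of a non-intact cell $U$ that lies in one component of $T_U-F$.

To verify the third case, take two vertices of the piece and any fault $v\in V(T_U)$. They lie below the same child of $v$, or both lie outside the subtree of $v$. So their tree path avoids $v$.

Call a piece $P\subseteq\gamma$ *small* if it has type 3 and at most $q$ vertices $x\in\gamma$ have $w(P,x)>0$. The remaining pieces of types 2 and 3 are *large*.

Discard the failed vertices, and apply these rules to the pieces $P$ in the core of each affected region $\Gamma$.

- **R1.** Unite $P$ with the piece of each $x\in N(\Gamma)\setminus F$ that has $w(P,x)>0$.
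- **R2.** If $P$ is small, unite it with the piece of each $x\in\gamma\setminus F$ that has $w(P,x)>0$.
- **R3.** Unite all large pieces of $\gamma$.

**Lemma 3.11.** *The pieces of $s$ and $t$ end up united if and only if $s$ and $t$ are connected in $G-F$.*

*Proof.* Every vertex of a type 2 piece lies in a giant component. A type 3 piece $P$ lies in one component $C$ of $G[\Gamma\setminus F]$. Any unaffected region adjacent to $P$ is a descendant of $\Gamma$, so it is contained in $C$. Thus every $x\in\gamma$ with $w(P,x)>0$ belongs to $N[C]$, and $C$ is giant whenever $P$ is large.

By (H3), all vertices in large pieces of $\gamma$ are connected in $G-F$. So every piece lies in one component of $G-F$, and R3 is sound. Rules R1 and R2 are sound by Lemma 3.10.

Conversely, consider an edge $ux$ of the graph in Lemma 3.10, with $u\in\gamma$. If $x\in N(\Gamma)$, then R1 unites their pieces. If $x\in\gamma$ and either piece is small, then R2 does, because $w$ is symmetric. Otherwise R3 does. ∎

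### 3.4 The Labeling Scheme

Fix a prime $p$ with $n^4<p\le2n^4$. Every vector $w(P,\cdot)$ is nonnegative, and its entries sum to less than $p$. To *decode* such a vector means to output it if it has at most $q$ nonzero entries, and otherwise to report that it has more.

**Lemma 3.12.** *There is an explicit $\mathbb F_p$-linear map $\mathrm{sk}$, with values of $O(q\log^2n)$ bits, from which every $\xi\in\mathbb Z_{\ge0}^n$ of sum less than $p$ can be decoded in $\mathrm{poly}(q,\log n)$ time. For any fixed family of $n^{O(q)}$ such vectors, there is a linear map that permits decoding of the family and whose values and description take $O(q\log n)$ bits.*

*Proof.* For $0\le j\le\lceil\log n\rceil$, let $\xi^{(j)}$ list the sums of $\xi$ over the dyadic intervals of depth $j$. Store the power sums $\sum_i\xi^{(j)}_i\,i^k\bmod p$ for $0\le k<2q$.

Decode from the top level down. If $\xi^{(j)}$ is known and has at most $q$ nonzero entries, nonnegativity confines the support of $\xi^{(j+1)}$ to at most $2q$ known positions. Solving a Vandermonde system recovers $\xi^{(j+1)}$. If some level has more than $q$ nonzero entries, then so does $\xi$.

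For the second statement, store the $2q$ power sums of $\xi$ alone. At most one $q$-sparse vector $\hat\xi\in\mathbb F_p^n$ has these sums. Also store the fingerprint $\sum_i\xi_i\alpha^i$ for some $\alpha\in\mathbb F_{p^r}$. Output $\hat\xi$ if it exists and has this fingerprint, and otherwise report a large support.

Each member of the family with $\hat\xi\ne\xi$ rules out at most $n$ values of $\alpha$. So a suitable $\alpha$ exists for some $r=O(q)$. ∎

The *record* of a set $A\subseteq\gamma$ consists of $\mathrm{sk}(w_0(A,\cdot)|_\gamma)$ and the numbers $w_0(A,x)$ for $x\in N(\Gamma)$.

**Definition 3.13 (Vertex Labels).** The label of $v$ contains:

1. the number of $v$ and the parameters of $\mathrm{sk}$;
2. for each region $\Gamma\ni v$, the interval $\gamma$, the set $N(\Gamma)$, and the record of $\gamma$;
3. each breakpoint of $v$, with the record of the corresponding prefix.

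*Proof of Theorem 3.1.* The labels of $F\cup\{s,t\}$ reveal all affected regions, their boundaries, and all pieces. The record of a piece is the difference of two known prefix records. Furthermore,
$$w(P,\cdot)=w_0(P,\cdot)-\sum_{R\text{ affected}}|P\cap N(R)|\cdot\mathbf 1_{N(R)}.$$
Every term of the sum is known, because $P$ is an interval and $N(R)$ is stored.

By linearity we obtain $w(P,x)$ for all $x\in N(\Gamma)$, as well as $\mathrm{sk}(w(P,\cdot)|_\gamma)$. Decoding the sketch tells whether a type 3 piece is small, and if so lists the vertices needed for R2. The piece containing a vertex is found from its number. We can therefore carry out R1–R3, and Lemma 3.11 answers the query.

A label holds $O(c)$ records and boundary lists.

For the existential hierarchy, $c=O(\log n)$, $a=16f$ and $q=f$. Only $n^{O(f)}$ vectors are decoded over all queries, so the second sketch of Lemma 3.12 applies. The label has $O(f\log^2n)$ bits.

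For the polynomial construction we use the explicit sketch. The label then has $O(c(a\log n+q\log^2n))=O(f\log^5n)$ bits. A query involves $O(cf)$ pieces and takes $\mathrm{poly}(f,\log n)$ time. ∎

## 4 Randomized Edge Fault Connectivity Labels

**Theorem 4.1.** *For every graph $G$ and $f\ge1$, one can construct in expected polynomial time labels of $O(\log n\log(2+f/\log n))$ bits that answer each fixed query $\langle s,t,F\rangle$ with $F\subseteq E$, $|F|\le f$, correctly with probability $1-1/\mathrm{poly}(n)$.*

*Proof.* Use the scheme of Section 2.3 with $D=2f+B$, replacing any signature that is too long by zero. A fixed query depends only on the family $\mathcal K$ of subsets of $F$. By Lemma 2.7, it fails with probability at most $3m2^{-L}+2^fe^{-f-B/2}=1/\mathrm{poly}(n)$. Signatures take $O(B\log(2+f/B))$ bits, and $B=\Theta(\log n)$. ∎

## 5 Conclusion and Open Problems

For vertex faults, the optimal label length is now known up to polylogarithmic factors, both with and without randomization. For edge faults, one of the two $\log n$ factors has been replaced by $\log f$. We did not reach the lower bound in either model.

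**Open Question 5.1.** Do $O(\log n)$-bit labels exist for any number of edge faults? Even $o(\log^2n)$ bits remains open for $f=n^{\Omega(1)}$.

**Open Question 5.2.** Can the labels of Theorem 2.1 be constructed by a deterministic polynomial-time algorithm, as those of [LPS26] can?

**Open Question 5.3.** Do $O(f\log n)$ bits suffice for vertex faults? Our existential scheme spends this much at each of $O(\log n)$ levels.
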